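\documentclass[11pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\define}[1]{\textbf{#1}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\orb}{\mathcal{O}}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\setminus}{\smallsetminus}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Veering triangulations are geometric after drilling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
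The veering triangulation of a generic pseudo-Anosov mapping torus is not geometric. We show that drilling finitely many closed orbits always repairs this: the veering triangulation of the drilled manifold can be made to consist of regular ideal tetrahedra. The same holds for every transitive pseudo-Anosov flow on a closed oriented $3$--manifold, which proves a conjecture of Parlak and Segerman. Behind these results is an analogue of Belyi's theorem. Outside finitely many closed orbits, every such flow is a finite cover of one fixed flow, the suspension flow on the figure-eight knot complement modulo an involution. The proof uses Fried's pairs of pants, the first-return map to a Markov rectangle, and the arithmetic of quadratic units.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $\varphi\colon S\to S$ be a pseudo-Anosov homeomorphism of a closed oriented surface. A \define{puncture set} for $\varphi$ is a finite, nonempty, invariant set $P\subset S$ that contains all singularities of the invariant foliations. (One-pronged singularities are permitted, so maps of punctured surfaces are included.) Agol \cite{Agol} constructed a canonical ideal triangulation $\tau_P$ of the mapping torus $M_P$ of $\varphi|_{S\setminus P}$, called the \define{veering triangulation}. Agol and Gu\'eritaud later extended the construction to transitive pseudo-Anosov flows. Drilling a suitable finite collection of closed orbits leaves a manifold with a veering triangulation, and this triangulation encodes the flow \cite{LMT,PS}.

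The manifold $M_P$ is hyperbolic. We call $\tau_P$ \define{geometric} if it is isotopic to a triangulation by positively oriented ideal hyperbolic tetrahedra in the complete metric. Agol asked whether this is always so. It is so for once-punctured torus bundles \cite{Lackenby,Gue06}, and every veering triangulation has a strict angle structure \cite{HRST}. However, Hodgson, Issa, and Segerman found counterexamples \cite{HIS}, and Worden's experiments indicated that counterexamples are the rule \cite{Worden}. Futer, Taylor, and Worden then proved that on every surface of complexity at least $2$, a generic mapping class has a non-geometric veering triangulation \cite{FTW}.

Those results concern the smallest possible puncture set. One may also add periodic orbits to $P$, which changes the manifold and the triangulation but leaves the dynamics alone. Parlak and Segerman found by computer that every non-geometric veering triangulation with at most $16$ tetrahedra becomes geometric when one further, well-chosen orbit is drilled. They conjectured that every transitive pseudo-Anosov flow can be encoded by a geometric veering triangulation \cite[Section 10]{PS}.

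We prove this conjecture, with the best possible shapes.

\begin{theorem}\label{thm:main}
Let $\varphi$ be a pseudo-Anosov homeomorphism. Every puncture set $P_0$ is contained in a puncture set $P$ for which the veering triangulation $\tau_P$ is geometric. In fact, $P$ can be chosen so that every tetrahedron of $\tau_P$ is a regular ideal tetrahedron.
\end{theorem}

\begin{theorem}\label{thm:flows}
Let $X$ be a transitive pseudo-Anosov flow on a closed oriented $3$--manifold $N$. Every finite collection of closed orbits is contained in a finite collection $\C$ such that the veering triangulation of $N\setminus\C$ associated to $X$ is geometric, and consists of regular ideal tetrahedra.
\end{theorem}

Thus Agol's question has a positive answer for every flow, once one is free to choose which orbits to drill. We note that Ge has recently announced that every cusped hyperbolic $3$--manifold has some geometric ideal triangulation \cite{Ge}. That result does not concern veering triangulations, and we do not use it.

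\subsection{Covering the figure-eight flow}
Let $A\in \mathrm{SL}(2,\ZZ)$ have trace greater than $2$, and let $M_A$ be the mapping torus of $A$ acting on the punctured torus $(\RR^2/\ZZ^2)\setminus\{0\}$. The involution $-I$ preserves the suspension flow on $M_A$, so the quotient orbifold $\orb_A=M_A/{\pm I}$ also carries a flow. For the cat map $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, the manifold $M_A$ is the figure-eight knot complement. Theorems \ref{thm:main} and \ref{thm:flows} follow from the fact that each of these flows is universal.

\begin{theorem}\label{thm:cover}
Let $\varphi$ be a pseudo-Anosov homeomorphism, and let $A\in \mathrm{SL}(2,\ZZ)$ have trace greater than $2$. Every puncture set $P_0$ is contained in a puncture set $P$ such that the following hold.
\begin{enumerate}
\item There is a finite orbifold covering $M_P\to\orb_A$ that sends oriented flow lines to oriented flow lines.
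\item The veering triangulations of $M_P$ and $M_A$ lift to the same triangulation of a common finite cover.
\item If the invariant foliations are orientable and $\varphi$ preserves their orientations, the covering in \textup{(1)} lifts to a covering $M_P\to M_A$.
\end{enumerate}
\end{theorem}

Belyi's theorem says that every algebraic curve over $\overline\QQ$ covers the thrice-punctured sphere after finitely many points are removed. Theorem \ref{thm:cover} is a statement of the same kind for flows. It has two further consequences. Call two flows \define{almost commensurable} if they have orbit equivalent finite covers after finitely many closed orbits are drilled from each.

\begin{corollary}\label{cor:ghys}
Consider transitive pseudo-Anosov flows on closed oriented $3$--manifolds.
\begin{enumerate}
\item Every finite collection of closed orbits of such a flow is contained in one whose complement is an arithmetic hyperbolic manifold, commensurable with the figure-eight knot complement.
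\item Any two such flows are almost commensurable.
\end{enumerate}
\end{corollary}

Part (1) is a dynamical counterpart to the universality of the figure-eight knot \cite{HLM}, and to Baker's theorem that every link is a sublink of an arithmetic link \cite{Baker}. For Anosov flows, part (2) was conjectured by Ghys; see \cite[Section 1.4]{Tsang24} for the history.

The closest earlier results show that certain Anosov flows are \emph{almost equivalent} to toral suspensions, meaning that no covers are needed after drilling. For those flows, Theorem \ref{thm:cover} follows, for suitable $A$, by multiplying the torus by an integer. They include geodesic flows of oriented surfaces and orbifolds \cite{Fried83,DS}. They also include transitive Anosov flows with orientable foliations that have a Birkhoff section of Penner type, or that live on graph manifolds \cite{Tsang24,Tsang26}. Barthelm\'e, Salmoiraghi, and Tsang connect every transitive Anosov flow with orientable foliations to a suspension by allowing a second kind of surgery \cite{BST}. Our argument is independent of these results, and places no restriction on singular orbits or orientability of the foliations. It does not address almost equivalence.

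\subsection{Fibers with quadratic stretch factor}
Drilling orbits enlarges the fibered cone of the mapping torus, and all fibers in that cone determine the same veering triangulation. By a theorem of Franks and Rykken \cite{FR}, a pseudo-Anosov map with orientable foliations and quadratic stretch factor is a branched cover of a toral automorphism. So the main step is to find a fiber with such a stretch factor.

\begin{theorem}\label{thm:quadratic}
Let $\varphi$ be a pseudo-Anosov homeomorphism, and let $\Lambda>1$ satisfy $\Lambda+\Lambda^{-1}\in\ZZ$. Every puncture set $P_0$ is contained in a puncture set $P$ such that $M_P$ has a fiber, transverse to the suspension flow of $\varphi$, whose monodromy has stretch factor a power of $\Lambda$.
\end{theorem}

The proof runs as follows. The stretch factor of a cohomology class $\theta$ is governed by one equation $\sum_U t^{\theta(U)}=1$, where $U$ ranges over the branches of the first-return map to a small rectangle. We fix $t=\Lambda^{-1}$ and measure the failure of this equation by a number $\delta$, the \emph{defect}. With the right normalization, $\delta$ has two properties.

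First, for a multiple of the original fiber class, $\delta$ is rational. This is a consequence of Poincar\'e duality.

Second, drilling one more orbit and adding a multiple of a pair of pants to $\theta$ changes $\delta$ by an explicit amount, which does not depend on the rest of the flow. One available change is $-1/(\Lambda^k+\Lambda^{-k}-2)$. Every positive integer divides one of these denominators, so finitely many moves bring $\delta$ to exactly $0$.

The pairs of pants are those from which Fried built Birkhoff sections \cite{Fried83}. The idea of adding a pair of pants to a fiber in order to control the new monodromy was used for torus bundles by Minakawa and by Dehornoy and Shannon \cite{DS}.

\subsection{Organization}
Section \ref{sec:background} reviews veering triangulations and cross-sections. Section \ref{sec:rectangles} defines the defect. Section \ref{sec:rational} proves that it is rational, and Section \ref{sec:pants} computes how it changes under a move. Theorem \ref{thm:quadratic} is proved in Section \ref{sec:quadratic}, and the remaining results in Section \ref{sec:covers}.

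\section{Background}\label{sec:background}

Throughout, $S$ is closed, connected, and oriented, and $\varphi$ preserves orientation. Linear Anosov maps of the torus count as pseudo-Anosov. See \cite{FLP} for the basic theory.

\subsection{Flat structures and suspensions}
The invariant foliations of $\varphi$ define a singular flat metric on $S$. In its natural coordinates, $\varphi$ has derivative $\pm\diag(\lambda,\lambda^{-1})$, where $\lambda>1$ is the \define{stretch factor}. A horizontal or vertical segment contains at most one periodic point. The number of periodic orbits of period $n$ has exponential growth rate $\lambda$.

The \define{orientation cover} $\widehat S\to S$ is the branched double cover whose points record an orientation of the horizontal direction. It is disconnected exactly when the foliations are orientable. It is a translation surface, and its deck involution $\sigma$ has derivative $-I$. The map $\varphi$ has a unique lift $\widehat\varphi$ with derivative $+\diag(\lambda,\lambda^{-1})$.

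Let $M$ be the mapping torus of $\varphi$, with its suspension flow, and identify $S$ with a fiber. Then $M_P$ is the complement in $M$ of the orbits through $P$. Closed orbits are always traversed once. The class $\theta_0\in H^1(M_P;\ZZ)$ dual to $S\setminus P$ assigns to a closed orbit its period. If $P\subset P'$, we use the same name for a class on $M_P$ and its restriction to $M_{P'}$.

\subsection{Veering triangulations}\label{sec:veering}
In Gu\'eritaud's description \cite{Gue16}, the tetrahedra of $\tau_P$ correspond to the maximal rectangles, with horizontal and vertical sides, in the universal cover of $S\setminus P$, taken up to the action of $\pi_1M_P$. Two tetrahedra are glued along a face when their rectangles have three boundary punctures in common. The construction therefore commutes with taking powers of $\varphi$, and with finite covers of $S\setminus P$ to which $\varphi$ lifts. A tetrahedron and its lifts have the same hyperbolic shape. Hence a veering triangulation is geometric if and only if its lift to such a cover is geometric; compare \cite[Section 9]{FTW}.

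For the cat map, the veering triangulation of $M_A$ is Thurston's decomposition of the figure-eight knot complement into two regular ideal tetrahedra.

The next theorem reduces flows to mapping tori. It is the existence theorem for Birkhoff sections.

\begin{theorem}[Fried \cite{Fried83}, Brunella \cite{Brunella}]\label{thm:birkhoff}
Let $X$ be a transitive pseudo-Anosov flow on a closed oriented $3$--manifold $N$. There is a finite collection $\C$ of closed orbits such that the flow on $N\setminus\C$ is orbit equivalent to the suspension flow on $M_P$, for some pseudo-Anosov map $\varphi$ and puncture set $P$.
\end{theorem}

Enlarging $\C$ amounts to enlarging $P$. The veering triangulation associated to $(X,\C)$ is built from the maximal rectangles in the orbit space of the universal cover of $N\setminus\C$; see \cite{LMT,PS}. That orbit space is the universal cover of $S\setminus P$, so the triangulation is $\tau_P$.

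\subsection{Cross-sections}
Blowing up each point of $P$ to its circle of directions compactifies $M_P$ to a manifold $\overline M_P$ with torus boundary, to which the flow extends smoothly. A \define{cross-section} is the interior of a fiber of a fibration $\overline M_P\to S^1$ with connected fibers transverse to the flow. The following combines results of Fried \cite{Fried82b} (see also \cite{McM00}) and Agol (see \cite[Proposition 2.7]{MT}).

\begin{theorem}\label{thm:face}
The first-return map to a cross-section of $M_P$ is pseudo-Anosov, with all singularities at the punctures. Its invariant foliations are cut out by the suspensions of the invariant foliations of $\varphi$. Its veering triangulation is isotopic to $\tau_P$.
\end{theorem}

For $\theta\in H^1(M_P;\ZZ)$ and $0<t<1$, set
\[
Z_\theta(t)=\sum_\gamma t^{\theta(\gamma)}\in(0,\infty],
\]
where $\gamma$ runs over the closed orbits in $M_P$. We will recognize cross-sections using the following form of the criterion of Schwartzman and Fried \cite{Schwartzman,Fried82a}.

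\begin{lemma}\label{lem:section}
Let $0<t<1$. Suppose that $Z_\theta(t)=\infty$, and that $Z_\theta(t')<\infty$ for all $0<t'<t$. Then there is an integer $d\ge1$ such that $\theta/d$ is dual to a cross-section whose first-return map has stretch factor $t^{-d}$.
\end{lemma}

\begin{proof}
Choose a Markov partition for $\varphi$ whose rectangles have no point of $P$ in their interiors \cite[Expos\'e 10]{FLP}. Its transition graph $\Gamma$ is strongly connected and is not a single cycle. Flow segments, together with paths inside the rectangles, define a map $\Gamma\to M_P$, so $\theta$ can be evaluated on closed directed paths. The boundaries of the rectangles contain finitely many periodic points, each with finitely many itineraries. Thus, with finitely many exceptions, primitive closed paths correspond bijectively to closed orbits in $M_P$, with the same values of $\theta$.

Suppose that $\theta(w)\le0$ for a simple cycle $w$. Choose an edge not in $w$, and a closed path $w'$, based at a vertex of $w$, that crosses this edge exactly once. The paths $w^jw'$ for $j\ge1$ are primitive and distinct, and satisfy $\theta(w^jw')\le\theta(w')$. This contradicts $Z_\theta(t')<\infty$. So $\theta\ge1$ on every simple cycle.

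Let $\eta$ be a smooth closed $1$--form on $\overline M_P$ representing $\theta$. Every directed path in $\Gamma$ decomposes into simple cycles and a remainder of bounded length. Hence there are constants $c_1,c_2>0$ such that the integral of $\eta$ along an orbit segment of length $n$ is at least $c_1n-c_2$. This holds first for orbits that avoid the boundary of the partition, and then for all orbits by continuity. Averaging $\eta$ under the flow for a long time gives a closed form in the class $\theta$ that is positive on the flow direction.

Write $\theta=d\theta_1$ with $\theta_1$ primitive and $d\geq 1$. Integrating $1/d$ times the averaged form gives a fibration with connected fibers transverse to the flow. Let $\mu$ be the stretch factor of the first-return map. A closed orbit $\gamma$ is a periodic orbit of this map, of period $\theta_1(\gamma)$. So the power series $Z_\theta$ has radius of convergence $\mu^{-1/d}$, which gives $\mu=t^{-d}$.
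\end{proof}

\section{Rectangles and their defects}\label{sec:rectangles}

In this section, we express the hypothesis of Lemma \ref{lem:section} as the vanishing of a single number.

\subsection{First returns}
A \define{rectangle} for $P$ is an embedded open Euclidean rectangle $R\subset S\setminus P$ with horizontal and vertical sides. We rescale coordinates so that $R=(0,1)^2$. Call $R$ \define{nice} if, for all $n\ge0$, it is disjoint from the $\varphi^n$--images of its vertical sides and from the $\varphi^{-n}$--images of its horizontal sides. The interior of a rectangle in a Markov partition is nice.

Let $R$ be nice. Each component of $R\cap\varphi^{-n}(R)$ is a strip of full height, which $\varphi^n$ maps onto a strip of full width. Each intermediate image of this strip misses $\partial R$, hence is contained in $R$ or disjoint from it. So the first-return map to $R$ consists of countably many \define{branches}
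\[
U\colon I_U\times(0,1)\longrightarrow(0,1)\times J_U,
\]
each the restriction of a power $\varphi^{n_U}$. The intervals $I_U$ are pairwise disjoint, as are the intervals $J_U$. The components of $R\cap\varphi^{-n}(R)$ correspond to the words in the branches with total return time $n$. We read words from left to right. Such a word is an affine map with derivative $\pm\diag(\lambda^n,\lambda^{-n})$, and it is \define{positive} if the sign is $+$. Every nonempty word has a unique fixed point in the closed square.

A branch $U$ determines a loop in $M_P$: follow the flow from a point of its strip until the first return, then close up inside $R$. Write $\theta(U)$ for the value of a class $\theta$ on this loop. Since $R$ is contractible, $\theta$ is additive on words.

\begin{definition}
A nice rectangle $R$ for $P$ is \define{cornered} if its closure is embedded, and it has two positive branches $B$ and $E$ whose fixed points are opposite corners of $R$ and belong to $P$.
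\end{definition}

After reflecting a coordinate if necessary, $B$ fixes $p_B=(0,0)$ and $E$ fixes $p_E=(1,1)$. With $\alpha=\lambda^{-n_B}$ and $\beta=\lambda^{-n_E}$, we have
\begin{equation}\label{eq:BE}
B(x,y)=\Big(\frac x\alpha,\ \alpha y\Big),\qquad
E(x,y)=\Big(1-\frac{1-x}{\beta},\ 1-\beta(1-y)\Big).
\end{equation}
Thus $I_B=J_B=(0,\alpha)$ and $I_E=J_E=(1-\beta,1)$. For every other branch, $I_U$ and $J_U$ lie in $(\alpha,1-\beta)$.

\begin{lemma}\label{lem:exists}
Every puncture set $P_0$ is contained in a puncture set $P$ that has a cornered rectangle $R$ with the following properties. The points $p_B,p_E$ are nonsingular, their orbits are distinct, and their least periods are $n_B,n_E$. These two orbits meet $\overline R$ only in $p_B$ and $p_E$.
\end{lemma}

\begin{proof}
Let $R_0\subset S\setminus P_0$ be the interior of a Markov rectangle. By Poincar\'e recurrence, the intervals $I_U$ have total length $1$. Each has length less than $1$, so $R_0$ has two distinct branches $U$ and $V$. After exchanging their names if necessary, the word $UV^j$ is positive for infinitely many $j$.

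The strip $R_1=I_U\times(0,1)$ is nice, and the words $UV^j$ give distinct branches of $R_1$. At most four branches have their fixed point on $\partial R_1$, since the domain or image of such a branch must abut a side. So $R_1$ has two positive branches with fixed points $p,p'\in R_1$. These points differ in both coordinates. Let $R$ be the rectangle with opposite corners $p$ and $p'$, so that $\overline R\subset R_1$.

The vertical segment of $R_1$ through $p$ returns to $R_1$, in forward time, only inside itself. The same holds for the horizontal segment in backward time, and for the segments through $p'$. Hence $R$ is nice, and the two chosen branches restrict to positive branches of $R$ fixing its corners. The orbits of $p$ and $p'$ meet $R_1$ only in $p$ and $p'$, respectively. Let $P$ be the union of $P_0$ and these two orbits.
\end{proof}

\subsection{The defect}
Fix a number $0<t<1$.

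\begin{definition}
A \define{state} is a triple $(P,R,\theta)$, where $R$ is a cornered rectangle for $P$ and $\theta\in H^1(M_P;\ZZ)$, such that
\begin{itemize}
\item $\theta(B)>0$ and $\theta(E)>0$;
\item the sum $m=\sum_{U\ne B,E}t^{\theta(U)}$ is finite;
\item the sum of $t^{\theta(\gamma)}$ over the closed orbits of $M_P$ that miss $R$ is finite.
\end{itemize}
Its \define{corner weights} are $a=t^{\theta(B)}$ and $b=t^{\theta(E)}$. Its \define{defect} is
\begin{equation}\label{eq:defect}
\delta=\frac{ab}{m+ab}-\frac{ab}{(1-a)(1-b)}.
\end{equation}
\end{definition}

Write $W(t)=\sum_U t^{\theta(U)}=a+b+m$. The identity
\begin{equation}\label{eq:W}
(1-a)(1-b)-(m+ab)=1-W(t)
\end{equation}
shows that $\delta$ has the same sign as $1-W(t)$.

\begin{lemma}\label{lem:zero}
If a state $(P,R,\theta)$ has defect $0$, then $\theta$ satisfies the hypotheses of Lemma \ref{lem:section}.
\end{lemma}

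\begin{proof}
The only periodic points on $\partial R$ are $p_B$ and $p_E$. Hence the fixed point of a word lies in $R$ unless the word is a power of $B$ or of $E$. So the closed orbits that meet $R$ correspond bijectively to the primitive cyclic words other than $B$ and $E$.

By \eqref{eq:W}, we have $W(t)=1$. As there are at least two branches, every $\theta(U)$ is positive. Thus $W(t')<1$ for $t'<t$. The standard identity
\[
\prod_{w}\big(1-(t')^{\theta(w)}\big)^{-1}=\sum_{j\ge0}W(t')^j,
\]
with the product over primitive cyclic words, now shows that the part of $Z_\theta(t')$ from orbits meeting $R$ is finite for $t'<t$ and infinite for $t'=t$. The part from orbits missing $R$ is finite at $t$. All but finitely many of its exponents are therefore positive, so it is also finite for $t'<t$.
\end{proof}

\section{Rationality of the defect}\label{sec:rational}

From now on, fix $\Lambda>1$ with $\Lambda+\Lambda^{-1}\in\ZZ$, and set $t=\Lambda^{-1}$. Then $t$ is a unit in the real quadratic ring $\ZZ[t]$, and its Galois conjugate is $t^{-1}$.

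\begin{proposition}\label{prop:rational}
Let $P$ and $R$ be given by Lemma \ref{lem:exists}, and let $k_0$ be an integer with $\Lambda^{k_0}>\lambda$. Then $(P,R,k_0\theta_0)$ is a state whose defect is a positive rational number.
\end{proposition}

\begin{proof}
Put $T=t^{k_0}<\lambda^{-1}$, so that $a=T^{n_B}$ and $b=T^{n_E}$. The sum of $T^{\theta_0(\gamma)}$ over all closed orbits converges. Let $g_n$ be the number of components of $R\cap\varphi^{-n}(R)$. These are disjoint strips of width $\lambda^{-n}$, so $g_n\le\lambda^n$. Therefore
\[
G=\sum_{n\ge0}g_nT^n=\sum_{j\ge0}W(t)^j
\]
is finite, and $W(t)<1$. So we have a state with $\delta>0$. Set $\Delta=(1-a)(1-b)$. By \eqref{eq:W}, we have $m+ab=\Delta-1/G$, hence
\begin{equation}\label{eq:deltaG}
\delta=\frac{ab}{\Delta^2}\Big(G-\frac1\Delta\Big)^{-1}.
\end{equation}
We now treat $T$ as a variable. We will show that the right side of \eqref{eq:deltaG} is a rational function over $\QQ$ that is invariant under $T\mapsto T^{-1}$. Its value at $t^{k_0}$ is then fixed by Galois conjugation, hence rational.

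\smallskip
\textbf{Step 1: An intersection form.}
Let $\ell$ be the diagonal of $R$ from $p_B$ to $p_E$. Let $e$ be its preimage in $\widehat S$, with both arcs oriented so that the horizontal coordinate increases. Blow up the points of $\widehat S$ over the orbits of $p_B$ and $p_E$ to circles of directions, obtaining a compact surface $\Sigma$. Since $B$ and $E$ are positive, the endpoints of the arcs $\widehat\varphi^{\,n}(e)$, $n\in\ZZ$, lie in a single quadrant of each boundary circle. Let $V\subset\partial\Sigma$ be the union of these closed quadrants. Then $\widehat\varphi$ preserves $V$ and induces an automorphism $\Phi$ of $H_1(\Sigma,V;\QQ)$.

For a relative cycle $y$, let $y^+$ and $y^-$ be obtained by sliding its endpoints just out of $V$, in the positive and negative directions along $\partial\Sigma$. Using algebraic intersection numbers, define
\[
\langle x,y\rangle=\tfrac12\,(x\cdot y^++x\cdot y^-)\qquad\text{for } x,y\in H_1(\Sigma,V;\QQ).
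\]
This form is $\Phi$--invariant. It is antisymmetric, because $x\cdot y^\pm=x^\mp\cdot y=-y\cdot x^\mp$. Suppose that $x$ and $y$ are transverse systems of arcs with distinct endpoints. Then each interior crossing contributes its sign to $\langle x,y\rangle$. Each pair of endpoints in the same component of $V$ contributes half the sign of the crossing created by sliding one past the other.

\smallskip
\textbf{Step 2: Counting crossings.}
Let $n\ge1$. The set $\varphi^n(R)\cap R$ consists of $g_n$ horizontal strips. In each of them, $\varphi^n(\ell)$ is a segment of slope $\lambda^{-2n}$ joining the vertical sides of $R$. This segment crosses $\ell$ once, passing from above to below, unless it ends at $p_B$ or $p_E$. By Lemma \ref{lem:exists}, it ends at $p_B$ exactly when the strip belongs to a power of $B$, and similarly for $p_E$. In these cases $\varphi^n(\ell)$ leaves $p_B$ below $\ell$, or arrives at $p_E$ above $\ell$. Sliding the endpoints past each other again creates a crossing from above to below.

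Each crossing and each common endpoint has two lifts to $\Sigma$. All of them have the same sign, independent of $n$, since every arc is oriented to the right. After changing the sign of the form if necessary, we get
\[
\langle\Phi^ne,e\rangle=2g_n-[\,n_B\mid n\,]-[\,n_E\mid n\,],
\]
where a bracket is $1$ if the divisibility holds and $0$ otherwise. This formula also holds for $n=0$, where both sides vanish. Summing over $n\ge 0$ gives
\begin{equation}\label{eq:h}
h(T):=\big\langle(1-T\Phi)^{-1}e,\,e\big\rangle=2G-\frac1{1-a}-\frac1{1-b}.
\end{equation}

\smallskip
\textbf{Step 3: Symmetry.}
The function $h$ lies in $\QQ(T)$. Since $(1-T^{-1}\Phi)^{-1}=-T\Phi^{-1}(1-T\Phi^{-1})^{-1}$, expanding at $T=0$ gives
\[
h(T^{-1})=-\sum_{n\ge1}\langle\Phi^{-n}e,e\rangle T^n=\sum_{n\ge1}\langle\Phi^ne,e\rangle T^n=h(T).
\]
By \eqref{eq:h},
\[
G-\frac1\Delta=\frac12\Big(h-\frac{a+b}{\Delta}\Big).
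\]
Both $(a+b)/\Delta$ and $ab/\Delta^2$ are unchanged when $a$ and $b$ are inverted. Hence \eqref{eq:deltaG} is invariant under $T\mapsto T^{-1}$, as required.
\end{proof}

\section{Adding a pair of pants}\label{sec:pants}

We now describe a move from one state to another. It changes the defect by an amount that depends only on the old and new corner weights.

\begin{proposition}\label{prop:move}
Let $(P,R,\theta)$ be a state with corner weights $a,b$ and defect $\delta$. Let $k\ge1$ be an integer, set $c=t^k$, and suppose that
\begin{equation}\label{eq:move}
\delta':=\delta+\frac{ab-c}{(1-a)(1-b)(1-c)}\ \ge\ 0.
\end{equation}
Then there is a state $(P',R',\theta')$, with $P\subset P'$, whose corner weights are $a,c$ and whose defect is $\delta'$.
\end{proposition}

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=4.2]
\fill[blue!12] (0,0) rectangle (0.3,0.7);
\fill[gray!30] (0.3,0)--(0.7,0)--(0.7,0.3)--(1,0.3)--(1,0.7)--(0.3,0.7)--cycle;
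\draw (0,0) rectangle (1,1);
\draw[dotted] (0.3,0)--(0.3,1) (0.7,0)--(0.7,1) (0,0.3)--(1,0.3) (0,0.7)--(1,0.7);
\draw[very thick] (0,0)--(0.3,0)--(0.3,0.7) (0.7,0.3)--(1,0.3)--(1,1);
\fill (0,0) circle (0.015); \fill (1,1) circle (0.015);
\fill (0.3,0.7) circle (0.015); \fill (0.7,0.3) circle (0.015);
\node[below left] at (0,0) {$p_B$}; \node[above right] at (1,1) {$p_E$};
\node[above right] at (0.3,0.7) {$(u,v)$}; \node[below right] at (0.7,0.3) {$(v,u)$};
\node at (0.15,0.5) {$R'$}; \node at (0.55,0.5) {$\Omega$};
\node[right] at (0.3,0.15) {$\ell_B$}; \node[right] at (1,0.5) {$\ell_E$};
\end{tikzpicture}
\caption{The nine cells of $R$, the new rectangle $R'$, and the polygon $\Omega$. The paths $\ell_B$ and $\ell_E$ are in bold.}
\label{fig:move}
\end{figure}

\begin{proof}
We construct $R'$, then construct $\theta'$, and then sum over the branches of $R'$. See Figure \ref{fig:move}.

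\smallskip
\textbf{Step 1: The new rectangle.}
In the notation of \eqref{eq:BE}, set $v=(1-\beta)/(1-\alpha\beta)$ and $u=\alpha v$. Then
\[
0<u<\alpha\le1-\beta<v<1,\qquad B(u,v)=(v,u),\qquad E(v,u)=(u,v).
\]
So $(u,v)$ is periodic, and its orbit meets $R$ in exactly two points. Let $P'$ be the union of $P$ and this orbit, and let $R'=(0,u)\times(0,v)$. This is a rectangle for $P'$ with embedded closure.

We check that $R'$ is nice. As $R'$ is open, it suffices to consider the open sides. The left and bottom sides lie in sides of $R$. The forward orbit of the right side meets $R$ only in the lines $x=u$ and $x=v$, which miss $R'$. The backward orbit of the top side meets $R$ only in the line $y=v$ and in the part of the line $y=u$ with $x\in I_E$. These also miss $R'$. The words $B$ and $BE$ give positive branches of $R'$ that fix $(0,0)$ and $(u,v)$. Hence $R'$ is cornered.

\smallskip
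\textbf{Step 2: The new class.}
Let $X_1=(0,u)$, $X_2=(u,v)$, and $X_3=(v,1)$, and consider the nine cells $C_{ij}=X_i\times X_j$. Apart from a grid segment, $R'$ is $C_{11}\cup C_{12}$. Let $\Omega$ be the closure of $C_{21}\cup C_{22}\cup C_{32}$. Consider the polygonal paths
\[
\ell_B\colon (0,0)\to(u,0)\to(u,v),\qquad \ell_E\colon (v,u)\to(1,u)\to(1,1).
\]
They lie in the closed strips of $B$ and $E$, respectively, and have endpoints in $P'$. Their images are
\[
B(\ell_B)\colon (0,0)\to(v,0)\to(v,u),\qquad E(\ell_E)\colon (u,v)\to(1,v)\to(1,1).
\]
Thus, as $1$--chains,
\[
\partial\Omega=\big(B(\ell_B)-\ell_B\big)-\big(E(\ell_E)-\ell_E\big).
\]
Sweep $\ell_B$ along the flow for time $n_B$, and $\ell_E$ for time $n_E$. Together with $\Omega$, the two swept bands form a $2$--cycle $Y$ in $M$ relative to the orbits through $P'$. (Up to sliding along the flow, $Y$ is Fried's pair of pants on the orbits of $p_B$, $p_E$, and $(u,v)$.) Intersection with $Y$ defines a class $\psi\in H^1(M_{P'};\ZZ)$. We orient $Y$ so that the flow crosses $\Omega$ positively.

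The bands consist of flow segments through horizontal and vertical leaves of points of $P'$. An orbit that avoids these leaves meets $Y$ only when it visits $\Omega$. This applies to every closed orbit of $M_{P'}$, and to almost every orbit starting in $R'$. Moreover $Y\cap R\subset\Omega$, so $Y$ misses $R'$. Therefore the value of $\psi$ on a closed orbit, or on a branch of $R'$, is its number of visits to $\Omega$.

Define
\[
\theta'=\theta+\big(k-\theta(B)-\theta(E)\big)\psi,\qquad s=t^{\,k-\theta(B)-\theta(E)}=\frac c{ab}.
\]
Passing from $\theta$ to $\theta'$ multiplies the weight of an orbit by $s$ for each visit to $\Omega$. The branch $B$ of $R'$ never visits $\Omega$, and the branch $BE$ visits it once, in $C_{21}$. So the new corner weights are $a$ and $sab=c$.

\smallskip
\textbf{Step 3: Summing over paths.}
The nine cells have the Markov property for the first-return map to $R$. By \eqref{eq:BE}, the branches act on the column index $i$ and the row index $j$ as follows.
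\[
\begin{array}{c|c|c}
\text{branch}&\text{columns}&\text{rows}\\ \hline
B&1\to1,2;\quad 2\to3&1,2\to1;\quad 3\to2\\
U\ne B,E&2\to1,2,3&1,2,3\to2\\
E&2\to1;\quad 3\to2,3&1\to2;\quad 2,3\to3
\end{array}
\]
Form the directed graph whose vertices are the cells and whose edges are these transitions. An edge labeled $U$ has weight $t^{\theta(U)}$, multiplied by $s$ if its initial cell lies in $\Omega$. The weight of a path is the product of the weights of its edges.

For each of the seven cells outside $R'$, let $w_{ij}$ be the total weight of the paths from $C_{ij}$ that end on first reaching $C_{11}$ or $C_{12}$. The branch $B$ carries $R'$ across $C_{11}$ and $C_{21}$. So the branches of $R'$ are $B$ itself, and $B$ followed by one of the paths counted by $w_{21}$. Their total weight under $\theta'$ is
\begin{equation}\label{eq:Wprime}
W'=a(1+w_{21}).
\end{equation}
Sorting paths by their first edge gives the linear system
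\begin{equation}\label{eq:system}
\begin{aligned}
w_{13}&=a(1+w_{22}), &\qquad w_{21}&=s(aw_{31}+mz+b),\\
w_{31}&=b(w_{22}+w_{32}), & w_{22}&=s(aw_{31}+mz+bw_{13}),\\
w_{32}&=sb(w_{23}+w_{33}), & w_{23}&=aw_{32}+mz+bw_{13},\\
w_{33}&=b(w_{23}+w_{33}),
\end{aligned}
\end{equation}
where $z$ abbreviates $1+w_{22}+w_{32}$.

Set $\nu=s(m+ab)=sm+c$ and $\kappa=(1-b)(1-c)$. Since $c/\nu=ab/(m+ab)$, equations \eqref{eq:defect} and \eqref{eq:move} give
\begin{equation}\label{eq:key}
\frac c\nu-\frac c\kappa
=\delta+\frac{ab}{(1-a)(1-b)}-\frac{c}{(1-b)(1-c)}
=\delta'+\frac{ac}{(1-a)(1-c)}.
\end{equation}
The right side is positive, so $\nu<\kappa$. Let $\rho=\nu/(\kappa-\nu)>0$, so that $\nu(1+\rho)=\kappa\rho$. Then \eqref{eq:system} has the solution
\begin{equation}\label{eq:solution}
\begin{gathered}
w_{31}=w_{32}=sw_{33}=b\rho,\qquad w_{22}=sw_{23}=(1-b)\rho,\\
w_{13}=a+a(1-b)\rho,\qquad w_{21}=\kappa\rho-c+sb,
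\end{gathered}
\end{equation}
with $z=1+\rho$. Indeed, the four equations on the left of \eqref{eq:system} are immediate. For the three on the right, note that
\[
s(aw_{31}+mz)=c\rho+sm(1+\rho)=\nu(1+\rho)-c=\kappa\rho-c,
\]
and that $sbw_{13}=c+c(1-b)\rho$. These two expressions add up to $(1-b)\rho$. The first also shows that $w_{21}>0$, so the solution is positive.

We must check that \eqref{eq:solution} gives the actual sums over paths. Write \eqref{eq:system} as $\mathbf w=K\mathbf w+\mathbf g$, where $K$ is the nonnegative $7\times7$ matrix of weights between the seven cells, and $\mathbf g$ records the edges into $R'$. From each of the seven cells there is a path into $R'$. So for the positive vector $\mathbf w$ in \eqref{eq:solution}, the vector
\[
\mathbf w-K^7\mathbf w=\mathbf g+K\mathbf g+\dots+K^6\mathbf g
\]
is strictly positive. Hence $K$ has spectral radius less than $1$. It follows that $\sum_{n\ge 0} K^n\mathbf g$ converges to $\mathbf w$, as desired.

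\smallskip
\textbf{Step 4: The new state.}
Let $m'=W'-a-c$ be the total weight of the branches of $R'$ other than $B$ and $BE$. By \eqref{eq:Wprime} and \eqref{eq:solution}, it is finite, and $m'+ac=a\kappa\rho$. Therefore
\[
\frac{ac}{m'+ac}=\frac{c}{\kappa\rho}=\frac c\nu-\frac c\kappa .
\]
By \eqref{eq:key}, the expression \eqref{eq:defect} for $(P',R',\theta')$ equals $\delta'$.

It remains to sum $t^{\theta'(\gamma)}$ over the closed orbits of $M_{P'}$ that miss $R'$. Those that also miss $R$ have $\psi(\gamma)=0$, so they contribute a finite amount by hypothesis. Those that meet $R$ avoid the grid lines, and determine distinct closed paths among the seven cells. They contribute at most $\sum_{n\ge1}\operatorname{tr}K^n<\infty$. Hence $(P',R',\theta')$ is a state.
\end{proof}

\section{Quadratic stretch factors}\label{sec:quadratic}

We can now bring the defect to zero. One move clears its denominator, and repeated moves of a second kind count down to $0$.

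\begin{proof}[Proof of Theorem \ref{thm:quadratic}]
By Lemma \ref{lem:exists} and Proposition \ref{prop:rational}, there is a state whose puncture set contains $P_0$ and whose defect $\delta_0$ is a positive rational number. Let $a,b$ be its corner weights, and let $q$ be the denominator of $\delta_0$.

The quotient of $\ZZ[t]$ by the nonzero element $q(1-a)(1-b)$ is a finite ring, in which $t$ is a unit. So we may choose $k\ge1$ such that $c=t^k$ satisfies
\begin{equation}\label{eq:choice}
c<ab\qquad\text{and}\qquad 1-c\ \in\ q(1-a)(1-b)\,\ZZ[t].
\end{equation}
Proposition \ref{prop:move} produces a state with corner weights $a,c$ and defect
\[
\delta_1=\delta_0+\frac{ab-c}{(1-a)(1-b)(1-c)}>0.
\]
Consider the positive number
\[
r=\delta_1\,\frac{(1-c)^2}{c}
=\delta_0\,\frac{(1-c)^2}{c}+\frac{(ab-c)(1-c)}{c\,(1-a)(1-b)}.
\]
Since $c$ is a unit, \eqref{eq:choice} shows that both summands lie in $\ZZ[t]$. Galois conjugation fixes $\delta_0$ and inverts $a$, $b$, and $c$, and this leaves both summands unchanged. Hence $r$ is a positive integer.

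Now apply Proposition \ref{prop:move} with the same $k$ to a state with corner weights $a,c$. The corner weights remain $a,c$, and the defect changes by
\[
\frac{ac-c}{(1-a)(1-c)^2}=-\frac{c}{(1-c)^2}=-\frac{\delta_1}{r}.
\]
We may do this $r$ times, because the defect stays nonnegative. The result is a state $(P,R,\theta)$ with $P_0\subset P$ and defect $0$. By Lemmas \ref{lem:zero} and \ref{lem:section}, the manifold $M_P$ has a cross-section whose first-return map has stretch factor $t^{-d}=\Lambda^d$ for some $d\ge1$.
\end{proof}

\section{Geometric triangulations via torus covers}\label{sec:covers}

Fix $A\in\mathrm{SL}(2,\ZZ)$ with trace greater than $2$, and let $\Lambda>1$ be its leading eigenvalue. The next lemma is a version of the theorems of Franks--Rykken \cite{FR} and Gutkin--Judge \cite{GJ}. We include the proof because we need control over the punctures and the target.

\begin{lemma}\label{lem:torus}
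Let $f\colon F\to F$ be a pseudo-Anosov map with stretch factor $\Lambda^d$, and let $Q$ be a puncture set, with preimage $\widehat Q\subset\widehat F$. There is a branched covering $\pi\colon\widehat F\to\RR^2/\ZZ^2$, branched only at points of $\widehat Q$, such that
\[
\pi(\widehat Q)=\{0\},\qquad \pi\circ\widehat f=A^d\circ\pi,\qquad \pi\circ\sigma=-\pi.
\]
It sends horizontal and vertical leaves to the unstable and stable leaves of $A$.
\end{lemma}

\begin{proof}
Put $D=\diag(\Lambda,\Lambda^{-1})$ and $\mu=\Lambda^d$. Let $F'$ be a component of $\widehat F$, and let $Q'=\widehat Q\cap F'$. Choose a lift $f'$ of $f$ that preserves $F'$. Its derivative is $\varepsilon D^d$, where $\varepsilon=\pm1$.

A pseudo-Anosov map with orientable foliations acts on real cohomology with a simple leading eigenvalue, equal to its stretch factor up to sign \cite[Theorem 5.3]{McM03}. Applying this to $f'$ and its inverse, we see that $\varepsilon\mu$ and $\varepsilon\mu^{-1}$ are simple eigenvalues on $H^1(F';\RR)$. They remain simple on $H^1(F',Q';\RR)$, since the additional eigenvalues come from a permutation of $Q'$. The eigenvectors are the classes of $dx$ and $dy$. Their span is the kernel of
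\[
f'^*+(f'^*)^{-1}-\varepsilon(\mu+\mu^{-1}),
\]
which is defined over $\QQ$. It follows that the periods of $(dx,dy)$ on $H_1(F',Q';\ZZ)$ form a lattice $L\subset\RR^2$. This lattice is invariant under $D^d$.

Choose oriented coordinates on the plane in which $A$ becomes $D$. In these coordinates, $\ZZ^2$ becomes a $D$--invariant lattice $L_A$. Since $\mu$ is irrational, no nonzero vector of $L$ or $L_A$ lies on an axis. Pick nonzero vectors $\xi\in L$ and $\xi_A\in L_A$ in the same quadrant, and let $H$ be the positive diagonal matrix with $H\xi=\xi_A$. As $H$ commutes with $D$, it sends the basis $\xi,D^d\xi$ of $L\otimes\QQ$ into $L_A$. After multiplying $H$ by a positive integer, we have $HL\subset L_A$.

Fix $p_0\in Q'$, and define
\[
\pi(p)=H\int_{p_0}^p(dx,dy)\ \in\ \RR^2/L_A\qquad\text{for } p\in F'.
\]
This map sends $Q'$ to $0$ and is a local homeomorphism away from $Q'$. Hence it is a branched covering, and it respects the two foliations. If $\widehat F$ is connected, the two equivariance formulas follow by comparing derivatives and values at $p_0$. Otherwise, extend $\pi$ to the second component by $\pi\circ\sigma=-\pi$. The same comparison then gives $\pi\circ\widehat f=A^d\circ\pi$.
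\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cover}]
By Theorem \ref{thm:quadratic}, there is a puncture set $P_1\supset P_0$ such that $M_{P_1}$ has a cross-section $F\setminus Q$ whose first-return map $f$ has stretch factor $\Lambda^d$. Let $\pi$ be given by Lemma \ref{lem:torus}. The finite set $\pi^{-1}(0)$ is invariant under $\sigma$ and $\widehat f$, so it is the preimage of a puncture set $Q^+\supset Q$ for $f$.

The points of $Q^+\setminus Q$ lie on finitely many closed orbits of $M_{P_1}$. Let $P$ be the union of $P_1$ and the points where these orbits cross $S$. Then $F\setminus Q^+$ is a cross-section of $M_P$. By Theorem \ref{thm:face}, the veering triangulation of $f|_{F\setminus Q^+}$ is $\tau_P$.

Let $\widehat M$ be the mapping torus of $\widehat f$ on $\widehat F\setminus\pi^{-1}(0)$. The involution $\sigma$ acts freely on $\widehat M$, with quotient $M_P$. On the other hand, $\pi$ induces a finite unbranched covering from $\widehat M$ to the mapping torus of $A^d$ on the punctured torus, hence to $M_A$. This covering respects the flows and intertwines $\sigma$ with $-I$. Passing to quotients proves (1).

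Both coverings $\widehat M\to M_P$ and $\widehat M\to M_A$ come from coverings of punctured fibers that respect the horizontal and vertical foliations. By Section \ref{sec:veering}, both veering triangulations lift to the veering triangulation of $\widehat f$. Restricting to a component of $\widehat M$ proves (2).

Finally, $\widehat M\to M_P$ is the double cover that orients the unstable direction transverse to the flow. This description does not depend on the cross-section. Under the hypothesis of (3) the double cover is trivial, so $M_P$ itself covers $M_A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:cover} with $A$ the cat map. The veering triangulation of $M_A$ is geometric and consists of regular ideal tetrahedra. By conclusion (2) and Section \ref{sec:veering}, the same is true of $\tau_P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flows} and Corollary \ref{cor:ghys}]
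Add the given closed orbits to the collection from Theorem \ref{thm:birkhoff}. The drilled flow is the suspension flow on some $M_{P_0}$. Apply Theorem \ref{thm:cover} with $A$ the cat map, and let $\C$ be the collection of orbits corresponding to the resulting set $P$. The veering triangulation of $N\setminus\C$ is $\tau_P$, which consists of regular ideal tetrahedra as above. This proves Theorem \ref{thm:flows}.

The manifold $N\setminus\C$ is commensurable with the figure-eight knot complement, which is arithmetic. This proves part (1) of the corollary. Given two flows, both drilled flows finitely cover the flow on the same orbifold $\orb_A$. Intersecting the two finite-index subgroups of its orbifold fundamental group gives a common finite cover, on which the two lifted flows have the same oriented orbits. This proves part (2).
\end{proof}

\begin{remark}
The proof drills very many orbits, and we have made no attempt to bound their number. In the experiments of Parlak and Segerman, one additional orbit was always enough to obtain a geometric triangulation, though not necessarily one with regular tetrahedra. We do not know whether one orbit suffices in general.
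\end{remark}

\end{document}
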